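\documentclass[10pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Pc}{\mathcal{P}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Steady states of the boundary Sine-Gordon model]
{Non-equilibrium steady states and the exact current of the boundary Sine-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

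\begin{abstract}
We study the boundary Sine-Gordon model under a bias, which describes an impurity in a Luttinger liquid and a point contact in a fractional quantum Hall bar. We work in real time and in the ultraviolet finite regime $0<g<1/2$, where the $S$-matrix is a convergent power series.
First, we prove that the adiabatic limit exists for every coupling, bias and temperature, including zero temperature. The interacting state forgets how the interaction was switched on, at a rate which does not depend on the coupling.
In the second part of the paper we prove that the current converges to the value conjectured by Fendley, Lesage and Saleur. This formula had been derived order by order in perturbation theory, whose domain of convergence excludes the strong backscattering regime. As consequences we obtain the Kane-Fisher law for the conductance and the zero temperature characteristic of Fendley, Ludwig and Saleur.
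\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

More than thirty years ago Kane and Fisher \cite{KF92} predicted that a single impurity, however weak, blocks the current in a repulsive Luttinger liquid at low temperature and low bias. Soon afterwards Fendley, Ludwig and Saleur \cite{FLS95} proposed an expression for the whole current-voltage characteristic, which has become a standard example of an exact result for an interacting quantum system far from equilibrium. To our knowledge, however, it has not been proved that the biased system reaches a steady state at all, apart from the cases where it is equivalent to a free one. In this paper we prove that it does, in the whole ultraviolet finite regime and without any smallness assumption, and we compute the steady current.

The model consists of a free chiral boson $X$ at inverse temperature $\beta\in(0,\infty]$, perturbed at one point of space. In the interaction picture the perturbation is
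\begin{equation}\label{eq:model}
H(t)=\lambda\left(e^{\ii Vt}\psi_+(t)+e^{-\ii Vt}\psi_-(t)\right),\qquad \psi_\pm(t)=\;:\!e^{\pm\ii X(t)}\!:\,,
\end{equation}
where $\lambda>0$ is the coupling constant, $V\in\RR$ is the bias and the vertex operators $\psi_\pm$ have scaling dimension $g$. We assume $0<g<1/2$ throughout. This includes the Laughlin states with filling fraction $g=1/3,1/5,\dots$, for which $\psi_\pm$ move a quasiparticle of charge $g$ from one edge to the other and $V/g$ is the applied voltage (we set $e=\hbar=1$). If $J$ is the number of quasiparticles transferred per unit time, the current through the contact is
\begin{equation}\label{eq:defI}
I=\frac{V}{2\pi}-gJ .
\end{equation}
The same model describes an overdamped quantum particle in a tilted cosine potential \cite{FZ85}.

The computation of $I$ in \cite{FLS95} rests on the Bethe ansatz and on the assumption that a Boltzmann equation is exact. Fendley, Lesage and Saleur \cite{FLeS96} conjectured that $I$ is obtained by continuing the partition function of a Coulomb gas on a circle to imaginary winding number. Checks of this conjecture in several limits are given in \cite{HW10}, and a strategy for proving it order by order, through a contour deformation at integer winding number, is sketched in \cite[Appendix B]{LS99}.
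The closest earlier work is due to Bazhanov, Lukyanov and Zamolodchikov. In \cite{BLZ99} they take the infinite time limit in each order of the perturbation series and identify the result with the expansion of an equilibrium quantity. In \cite{BLZ01}, following \cite{DT99}, they express it through the reflection amplitude of a Schr\"odinger operator. The series obtained in this way has a finite radius of convergence, and its effective parameter diverges when temperature and bias tend to zero. Hence a termwise limit does not determine the long time behaviour in the regime considered by Kane and Fisher. The same obstacle excludes the weak coupling methods by which steady states of other systems were constructed in \cite{JP02,FMU03}.

Our starting point is the work of Bahns, Pinamonti and Rejzner \cite{BPR23} on equilibrium states of the massive Sine-Gordon theory, from which we take two ideas. The first one, see also \cite{BR18,BFR21}, is that the real time $S$-matrix can be summed, because its terms are dominated by a classical Coulomb gas which is controlled by the Cauchy determinant as in \cite{Fro76}. The second one, based on \cite{Ara73,FL14}, is that the KMS condition collapses the interaction to a single time, where it becomes a Coulomb gas in imaginary time. In \cite{BPR23} the remaining cutoff is removed by a cluster expansion at large mass. Here there is no such parameter, and for $V\neq0$ the steady state is not a KMS state, so both ideas have to be supplemented.

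In section \ref{se:S} we adapt the first idea to \eqref{eq:model}. In section \ref{se:adiabatic} we prove the main estimate, Theorem \ref{thm:memory}. It states that an arbitrary change of the coupling, made at least a time $s$ before an interval of length $\ell$, changes the state in that interval by at most
\[
5\min\left\{e^{-2\pi gs/\beta},\,(1+2s/\ell)^{-g}\right\}
\]
in norm. The coupling may be arbitrarily large and may depend on time in any way. The existence of the steady state follows (Corollary \ref{cor:ness}).

In section \ref{se:current} we show that $J$ is the imaginary part of a function of $V$ which is bounded and holomorphic in the upper half plane. At the imaginary values $V\in 2\pi\ii\mathbb{N}/\beta$ the second idea applies, and these values determine the function. (Imaginary voltages of this kind are also the basis of the numerical method of \cite{HH07}.) The result is Theorem \ref{thm:current}, which proves the conjecture of \cite{FLeS96} for $g<1/2$. It can be put in the following form. For $\beta<\infty$ set
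\begin{equation}\label{eq:kx}
k=\frac{\beta V}{4\pi},\qquad x=\left(\frac{2\pi\lambda}{\Gamma(g)}\right)^2\left(\frac{\beta}{2\pi}\right)^{2-2g},
\end{equation}
and let $\phi$ be the real solution, unique up to a factor, of
\begin{equation}\label{eq:ode}
-\phi''(y)+\left(e^{y}+xe^{gy}\right)\phi(y)=k^2\phi(y)
\end{equation}
which decays as $y\to+\infty$. Then
\begin{equation}\label{eq:T}
I=\frac{V}{2\pi}\,\Tc(k,x),\qquad
\Tc(k,x):=\frac{\int_\RR e^y\phi^2\,dy}{\int_\RR(e^y+gxe^{gy})\phi^2\,dy}.
\end{equation}
In section \ref{se:low} we deduce that the conductance vanishes like $\beta^{2-2/g}$ for every $\lambda>0$ (Theorem \ref{thm:KF}), and we compute the current at zero temperature (Theorem \ref{thm:vacuum}). Two facts about the Coulomb gas on the circle, which are known in the physics literature, are proved in the appendices. We do not treat $g\geq1/2$, the fluctuations of the current, or the equivalence of \eqref{eq:T} with the thermodynamic Bethe ansatz equations of \cite{FLS95}.

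\subsection{The free field and its states}

We set
\[
D(z):=\frac{\ii\beta}{\pi}\sinh\frac{\pi z}{\beta}\quad(\beta<\infty),\qquad D(z):=\ii z\quad(\beta=\infty).
\]
We have $\re D\geq0$ in the strip $-\beta\leq\im z\leq0$, where powers and logarithms of $D$ are taken with the principal branch. For real $t$ we have $|D(t)|\geq|t|$ and $\log D(t)=\log|D(t)|+\frac{\ii\pi}{2}\sgn t$.

A {\bf test function} is a bounded continuous $f:\RR\to\RR$ such that $\int|f|\log(2+|D|)<\infty$ and $\int f\in\mathbb{Z}$. It is {\bf neutral} if $\int f=0$. The {\bf Weyl operators} $W(f)=e^{\ii X(f)}$ are unitary and satisfy
\begin{equation}\label{eq:weyl}
W(f_1)W(f_2)=\exp\left(\ii\pi g\iint f_1(t)\sgn(t-t')f_2(t')\,dt\,dt'\right)W(f_1+f_2).
\end{equation}
Since the field is chiral, its values at one point and at all times give the field everywhere. With $\hat f(\nu)=\int e^{\ii\nu t}f(t)dt$, we put for neutral test functions
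\begin{equation}\label{eq:cov}
(f_1,f_2):=-2g\iint f_1(t)\log|D(t-t')|f_2(t')\,dt\,dt'
=g\int_\RR\frac{\coth(\beta\nu/2)}{\nu}\,\overline{\hat f_1(\nu)}\hat f_2(\nu)\,d\nu .
\end{equation}
For $\beta=\infty$, both $\coth(\beta\nu/2)$ and $\tanh(\beta\nu/2)$ stand for $\sgn\nu$. The {\bf free state} is
\[
\omega(W(f)):=e^{-\frac12(f,f)}\ \text{ if $f$ is neutral},\qquad \omega(W(f)):=0\ \text{ otherwise}.
\]
On neutral test functions this is the usual quasifree thermal or vacuum state, and the extension by zero preserves positivity. We denote its GNS vector by $\Omega$.

\subsection{The algebra of vertex operators}

Let $\delta_\epsilon\geq0$ be a standard mollifier. For $\sigma=\pm1$ the regularized vertex operator is
\[
\psi^\epsilon_\sigma(t):=\exp\left(-g\iint\delta_\epsilon(u)\log|D(u-u')|\delta_\epsilon(u')\,du\,du'\right)W(\sigma\delta_\epsilon(\cdot-t)).
\]
For $\sigma\in\{\pm1\}^n$ we define
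\[
\Wc_\sigma(z_1,\dots,z_n):=\prod_{j<l}D(z_j-z_l)^{2g\sigma_j\sigma_l}\ \text{ if }\sum_j\sigma_j=0,\qquad\Wc_\sigma:=0\ \text{ otherwise}.
\]
This function is locally integrable on $\RR^n$, see Lemma \ref{le:cauchy} below.

\begin{df}
A {\bf monomial} is an expression
\begin{equation}\label{eq:monomial}
M=\int K(t)\,\psi_{\sigma_1}(t_1)\cdots\psi_{\sigma_n}(t_n)\,dt\;W(f),
\end{equation}
where $n\geq0$, $K$ is bounded, measurable and compactly supported, and $f$ is neutral. Its {\bf charge} is $\sum_j\sigma_j$. It is {\bf localized} in an interval $\Lambda$ if $\supp K\subset\Lambda^n$ and $\supp f\subset\Lambda$.
\end{df}

\begin{prop}
Let $M^\epsilon$ be obtained from \eqref{eq:monomial} by replacing $\psi$ with $\psi^\epsilon$. The vectors $M_1^\epsilon\cdots M_r^\epsilon\Omega$ converge as $\epsilon\to0$. On the span of the limits the monomials act as operators, they span a $*$-algebra $\Pc$, and
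\begin{equation}\label{eq:omegaM}
\omega(M):=\langle\Omega,M\Omega\rangle=e^{-\frac12(f,f)}\int K(t)\Wc_\sigma(t)\exp\Big(2g\sum_j\sigma_j\int\log D(t_j-t')f(t')dt'\Big)dt .
\end{equation}
\end{prop}

\begin{proof}
For $\sum\sigma_j=0$, \eqref{eq:weyl} and \eqref{eq:cov} give
\[
\omega\left(\psi^{\epsilon_1}_{\sigma_1}(t_1)\cdots\psi^{\epsilon_n}_{\sigma_n}(t_n)\right)=\exp\mathbb{E}\sum_{j<l}2g\sigma_j\sigma_l\log D(t_j+u_j-t_l-u_l),
\]
where the $u_j$ are independent random variables with densities $\delta_{\epsilon_j}$. When all $\epsilon_j\to0$ this tends to $\Wc_\sigma(t)$ almost everywhere. By Jensen's inequality its modulus is at most $\mathbb{E}|\Wc_\sigma(t+u)|$, which converges in $L^1_{\rm loc}$. Hence the convergence holds in $L^1_{\rm loc}$. Inserting neutral Weyl operators only produces factors which converge locally uniformly, as in \eqref{eq:omegaM}. Thus all scalar products of the vectors in the statement converge, with independent regularization parameters, and so do the vectors. The action of $M$ is well defined because its formal adjoint acts on the same span. Finally, moving a Weyl operator through vertex operators multiplies $K$ by a phase, so products and adjoints of monomials are monomials.
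\end{proof}

From now on the Hilbert space is the closure of $\Pc\Omega$. The {\bf charge operator} $Q$ is the self-adjoint operator which multiplies $M\Omega$ by the charge of $M$. The algebra of {\bf observables} $\mathfrak{A}(\Lambda)$ is the von Neumann algebra generated by the $W(f)$ with $f$ neutral and supported in $\Lambda$. By \eqref{eq:weyl}, if $M$ has charge $q$ and is localized later than $t$, then
\begin{equation}\label{eq:exchange}
\psi_\sigma(t)M=e^{-2\pi\ii g\sigma q}M\psi_\sigma(t),
\end{equation}
and the opposite phase appears if $M$ is localized earlier than $t$. Identities of this type are understood under the integral sign in \eqref{eq:monomial}.

\section{Convergence of the S-matrix}\label{se:S}

\subsection{The S-matrix on a bounded time interval}

A {\bf coupling} is a bounded measurable function $\kappa:\RR\to\mathbb{C}$ with compact support. We write $\kappa_+=\kappa$, $\kappa_-=\overline\kappa$, $H_\kappa=\kappa_+\psi_++\kappa_-\psi_-$ and
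\[
S(\kappa):=\sum_{n\geq0}S_n(\kappa),\qquad S_n(\kappa):=(-\ii)^n\int_{t_1>\dots>t_n}H_\kappa(t_1)\cdots H_\kappa(t_n)\,dt\in\Pc .
\]
Like every Dyson series, $S(\kappa)$ is unitary order by order, and order by order it satisfies
\begin{equation}\label{eq:factor}
S(\kappa)=S(\kappa1_{[a,\infty)})\,S(\kappa1_{(-\infty,a)}),\qquad a\in\RR .
\end{equation}
For a bounded interval $\Lambda$ we put $b_\Lambda:=\iint_{\Lambda^2}|t-t'|^{-2g}dt\,dt'$.

\begin{thm}\label{thm:S}
The series $S(\kappa)$ converges strongly on $\Pc\Omega$ and extends to a unitary operator. For every $O\in\Pc$ the series
\begin{equation}\label{eq:omegakappa}
\omega_\kappa(O):=\sum_{j,l\geq0}\omega\left(S_j(\kappa)^*OS_l(\kappa)\right)
\end{equation}
converges absolutely.
\end{thm}

\begin{proof}
Let $M$ be as in \eqref{eq:monomial} with $\supp K\subset\Lambda^n$. Moving $W(f)$ to the left and applying Lemma \ref{le:cauchy} we get
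\begin{equation}\label{eq:norm}
\|M\Omega\|\leq\|M\|_\Lambda:=\|K\|_\infty\sqrt{n!\,b_\Lambda^n}.
\end{equation}
We write $S_j$ as $1/j!$ times an integral over $\RR^j$ and use \eqref{eq:exchange} to bring the factors into a fixed order. This shows that $S_j$ is a sum of $2^j$ monomials whose kernels are bounded by $\|\kappa\|^j_\infty/j!$. Taking $\Lambda\supset\supp\kappa$ we obtain
\[
\|S_jM\Omega\|+\|S_j^*M\Omega\|\leq2\|K\|_\infty\frac{(2\|\kappa\|_\infty)^j}{j!}\sqrt{(n+j)!\,b_\Lambda^{n+j}},
\]
which is summable. By unitarity in each order, $\sum S_j$ and $\sum S_j^*$ are mutually adjoint isometries on $\Pc\Omega$, so they extend to unitary operators. In the same way, if the term $(j,l)$ of \eqref{eq:omegakappa} is written by means of \eqref{eq:omegaM}, the integrals of the moduli of its integrands add up to at most
\begin{equation}\label{eq:termbound}
C^{j+l+1}\frac{\sqrt{(j+l)!}}{j!\,l!},
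\end{equation}
where $C$ depends on $\kappa$ and $O$. This is summable as well.
\end{proof}

For a bounded operator $O$ we set $\omega_\kappa(O):=\langle S(\kappa)\Omega,OS(\kappa)\Omega\rangle$, in agreement with \eqref{eq:omegakappa}. The following lemma, used above, is the one-dimensional version of the estimate in \cite{Fro76,BPR23}.

\begin{lemma}\label{le:cauchy}
(Cauchy determinant) Let $a_1,\dots,a_n$ be the arguments of $\Wc_\sigma$ with $\sigma_j=1$ and $a'_1,\dots,a'_n$ those with $\sigma_j=-1$; they may be complex. For $0<2gr\leq1$,
\begin{equation}\label{eq:cauchy}
|\Wc_\sigma|^r\leq\sum_{\pi}\prod_{j=1}^n|D(a_j-a'_{\pi(j)})|^{-2gr},
\end{equation}
where $\pi$ runs over the permutations of $n$ elements. In particular $\int_{\Lambda^{2n}}|\Wc_\sigma|\leq n!\,b_\Lambda^n$ for every $\beta$.
\end{lemma}

\begin{proof}
Cauchy's identity, in the variables $e^{2\pi z/\beta}$ if $\beta<\infty$, gives $|\Wc_\sigma|=|\det(D(a_j-a'_l)^{-1})|^{2g}$. We expand the determinant and use that $y\mapsto y^{2gr}$ is subadditive. The last claim follows from $|D(t)|\geq|t|$.
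\end{proof}

\subsection{The retarded expansion}

Given an integer $q_0$ and $\sigma\in\{\pm1\}^m$, we introduce the {\bf cumulative charges} $q_j:=q_0+\sigma_1+\dots+\sigma_j$ and the coefficient
\[
c_{q_0}(\sigma):=\prod_{j=1}^m\ii\left(e^{-2\pi\ii g\sigma_jq_{j-1}}-1\right).
\]
The next formula is taken from \cite[Section 2]{BLZ99}.

\begin{lemma}\label{le:retarded}
Let $O$ be a monomial of charge $q_0$ localized in $[0,\infty)$ and let $\kappa$ vanish on $(0,\infty)$. The term of order $m$ in $S(\kappa)^*OS(\kappa)$ is
\begin{equation}\label{eq:retarded}
\sum_{\sigma}c_{q_0}(\sigma)\int_{0>t_1>\dots>t_m}\prod_{j=1}^m\kappa_{\sigma_j}(t_j)\;O\,\psi_{\sigma_1}(t_1)\cdots\psi_{\sigma_m}(t_m)\,dt .
\end{equation}
If $c_{q_0}(\sigma)\neq0$, then $q_0,\dots,q_{m-1}$ are all $\geq1$ or all $\leq-1$.
\end{lemma}

\begin{proof}
The term of order $m$ is the integral of $\ii^m[H_\kappa(t_m),\dots[H_\kappa(t_1),O]\dots]$ over $t_1>\dots>t_m$, and each commutator is evaluated by \eqref{eq:exchange}. The coefficient vanishes if one of $q_0,\dots,q_{m-1}$ is zero, and consecutive $q_j$ differ by one.
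\end{proof}

We shall combine this with a summation by parts. If $h(0)=0$ and $t_0:=0$, then
\begin{equation}\label{eq:abel}
\sum_{j=1}^m\sigma_jh(t_j)=\sum_{j=1}^mq_{j-1}\big(h(t_{j-1})-h(t_j)\big)+q_mh(t_m).
\end{equation}

\section{Loss of memory and the adiabatic limit}\label{se:adiabatic}

\subsection{Idea of the method}

The bounds of section \ref{se:S} deteriorate as the support of $\kappa$ grows, and the only uniform information available is unitarity. To exploit it we multiply $\kappa$ by $e^{\ii\xi h}$, where $h$ increases by one between the remote past and the time of observation. By Lemma \ref{le:retarded} and \eqref{eq:abel}, every contribution which depends on the remote past oscillates in $\xi$ with a frequency of modulus at least one. On the other hand, an imaginary part of $\xi$ can be produced by two Weyl operators, at a Gaussian cost which is small if $h$ varies slowly. This step is in the spirit of the complex translations of McBryan and Spencer \cite{MS77}. It remains to observe that a function without low frequencies which grows slowly in the imaginary direction has to be small.

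\subsection{The main estimate}

For $s,\ell>0$ let
\[
\varepsilon(s,\ell):=\min\left\{e^{-2\pi gs/\beta},\,(1+2s/\ell)^{-g}\right\}.
\]

\begin{thm}\label{thm:memory}
Let $\kappa,\kappa'$ be two couplings which coincide on $[-s,\ell]$.
\begin{itemize}
\item[a)] For every $O\in\mathfrak{A}([0,\ell])$,
\[
|\omega_\kappa(O)-\omega_{\kappa'}(O)|\leq5\,\varepsilon(s,\ell)\,\|O\| .
\]
\item[b)] If $\kappa,\kappa'$ vanish on $(0,\infty)$ and $O$ is a monomial localized in $[0,\ell]$, the same holds with $\|O\|$ replaced by the quantity $\|O\|_{[0,\ell]}$ of \eqref{eq:norm}. Moreover $|\omega_\kappa(O)|\leq\|O\|_{[0,\ell]}$.
\end{itemize}
\end{thm}

\begin{proof}
In case a), by Kaplansky's density theorem we may assume that $O$ is a linear combination of neutral Weyl operators localized in $[0,\ell]$. Then $O$ commutes with $\psi_\pm(t)$ for $t>\ell$, so by \eqref{eq:factor} we may also assume that $\kappa$ and $\kappa'$ vanish on $(\ell,\infty)$. We put $B=\|O\|$ in case a) and $B=\|O\|_{[0,\ell]}$ in case b).

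We call a smooth real function $h$ {\bf admissible} if $h'$ has compact support, $h=-1$ on $(-\infty,-s]$, $h$ is nondecreasing on $[-s,0]$ and $h=0$ on $[0,\ell]$. For $\beta=\infty$ we require in addition that $\int h'=0$. We fix such a function and put
\[
\Ec(h):=\frac{1}{4\pi^2g}\int_\RR\frac{\tanh(\beta\nu/2)}{\nu}\,|\widehat{h'}(\nu)|^2\,d\nu .
\]
For $\zeta\in\mathbb{C}$, let $M^{(\zeta)}$ be obtained from a monomial $M$ by multiplying its kernel by $e^{\ii\zeta A}$, where $A=\sum_j\sigma_jh(t_j)$. We define
\[
G_\kappa(\zeta):=\sum_{j,l}\omega\left((S_j(\kappa)^*OS_l(\kappa))^{(\zeta)}\right)=\int_\RR e^{\ii\zeta A}\,d\mu_\kappa(A).
\]
The term $(j,l)$ contributes to $\mu_\kappa$ a complex measure which is supported in $|A|\leq j+l$ and whose total variation is bounded by \eqref{eq:termbound}. Hence $|\mu_\kappa|$ has exponential moments of every order. Since $h$ vanishes on $[0,\ell]$, for real $\xi$ we have $G_\kappa(\xi)=\omega_{\kappa_\xi}(O)$, where $\kappa_\xi:=e^{\ii\xi h}\kappa$.

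We first show that
\begin{equation}\label{eq:gap}
\mu_\kappa-\mu_{\kappa'}\ \text{ vanishes on }(-1,1).
\end{equation}
It suffices to do this in each order. We apply \eqref{eq:factor} with $a=0$. In each order, $S(\kappa1_{[0,\ell]})^*OS(\kappa1_{[0,\ell]})$ is a finite sum of monomials localized in $[0,\ell]$. They do not depend on $\xi$ and are the same for $\kappa$ and $\kappa'$. To each of them we apply Lemma \ref{le:retarded}. In the difference $G_\kappa(\xi)-G_{\kappa'}(\xi)$ the terms with $m=0$ cancel, and so do the parts of the integrals with $t_m>-s$. In the remaining ones $h(t_m)=-1$, and $q_m=0$ because $\omega$ vanishes on charged monomials. The numbers $q_0,\dots,q_{m-1}$ are nonzero integers of the same sign and $h$ is monotone, so \eqref{eq:abel} gives $|A|\geq h(0)-h(t_m)=1$. This proves \eqref{eq:gap}.

Next we bound $G_\kappa$ at complex arguments. By Lemma \ref{le:shift}, for real $\xi,\eta$ there is a neutral Weyl operator $Y$ such that
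\[
G_\kappa(\xi-\ii\eta)=e^{\eta^2\Ec(h)/2}\Big\langle S(\kappa_\xi)Y^*\Omega,\sum_lOS_l(\kappa_\xi)Y\Omega\Big\rangle .
\]
The first vector has norm one. In case a) the second one has norm at most $\|O\|$. In case b), if $q$ is the charge of $O$, it equals $S(e^{2\pi\ii gq}\kappa_\xi)OY\Omega$ by \eqref{eq:exchange}, and its norm is $\|OY\Omega\|\leq\|O\|_{[0,\ell]}$. In both cases
\begin{equation}\label{eq:growth}
|G_\kappa(\xi-\ii\eta)|\leq B\,e^{\eta^2\Ec(h)/2}.
\end{equation}
In particular $|\omega_\kappa(O)|\leq B$. The same bounds hold for $\kappa'$.

By \eqref{eq:gap} and \eqref{eq:growth} we can apply Lemma \ref{le:fourier} to $\mu_\kappa-\mu_{\kappa'}$. Choosing $\eta=1/\Ec(h)$ and writing $y=e^{-1/(2\Ec(h))}$ we find
\[
|\omega_\kappa(O)-\omega_{\kappa'}(O)|\leq\frac{2Be^{\eta/2}}{\sinh\eta}=\frac{4By}{1-y^4}.
\]
This is at most $5By$ if $y\leq2/5$. If $y>2/5$ the trivial bound $2B$ is smaller than $5By$. By Lemma \ref{le:capacity}, the infimum of $y$ over admissible $h$ is at most $\varepsilon(s,\ell)$.
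\end{proof}

\begin{cor}\label{cor:ness}
Let $\kappa:\RR\to\mathbb{C}$ be measurable and locally bounded, and let $\kappa_n$ be couplings with $\kappa_n=\kappa$ on $[-n,n]$. For every bounded interval $\Lambda$ the states $\omega_{\kappa_n}$ converge in norm on $\mathfrak{A}(\Lambda)$ to a normal state, which does not depend on the choice of the $\kappa_n$. For $\kappa(t)=\lambda e^{\ii Vt}$ the limit is invariant under translations.
\end{cor}

\begin{proof}
The first claim follows from Theorem \ref{thm:memory} and the translation invariance of $\omega$. A translation multiplies $\lambda e^{\ii Vt}$ by a constant phase, and $\omega_{e^{\ii\theta}\kappa_n}=\omega_{\kappa_n}$ on $\mathfrak{A}(\Lambda)$ because $S(e^{\ii\theta}\kappa_n)\Omega=e^{\ii\theta Q}S(\kappa_n)\Omega$.
\end{proof}

The limit for $\kappa=\lambda e^{\ii Vt}$ describes the outgoing field. For $\kappa=\lambda e^{\ii Vt}1_{(-\infty,0]}$ one obtains the steady state of the whole system at a fixed time.

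\subsection{Technical lemmata}

\begin{lemma}\label{le:shift}
For admissible $h$ and $\eta\in\RR$ there is a neutral Weyl operator $Y$ such that
\[
\omega(M^{(\xi-\ii\eta)})=e^{\eta^2\Ec(h)/2}\,\omega(YM^{(\xi)}Y)
\]
for all real $\xi$ and all monomials \eqref{eq:monomial} with $\supp f\subset[0,\ell]$.
\end{lemma}

\begin{proof}
We define a real function $\rho$ by $\hat\rho(\nu)=\frac{\ii}{2\pi g}\tanh(\beta\nu/2)\widehat{h'}(\nu)$. For $\beta<\infty$ it is a Schwartz function. For $\beta=\infty$ it is a multiple of the Hilbert transform of $h'$, which is smooth and $O(t^{-2})$ because $\int h'=0$. In both cases $\rho$ is a neutral test function.

Let $f_1$ be neutral and $n(t)=\int_t^\infty f_1$, so that $\hat f_1=\ii\nu\hat n$. By \eqref{eq:cov} and Plancherel's theorem, $(f_1,\rho)=\int nh'=\int f_1h$ and $(\rho,\rho)=\Ec(h)$. We take $Y=W(-\eta\rho/2)$. The two phases coming from \eqref{eq:weyl} cancel in $YW(f_1)Y=W(f_1-\eta\rho)$, and therefore
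\[
\omega(YW(f_1)Y)=e^{-\eta^2\Ec(h)/2}\,e^{\eta\int f_1h}\,\omega(W(f_1)).
\]
If $f_1$ is not neutral, both sides vanish. We apply this to $f_1=f+\sum_j\sigma_j\delta_\epsilon(\cdot-t_j)$, integrate against the kernel of $M^{(\xi)}$ and let $\epsilon\to0$. Since $\int fh=0$, the claim follows.
\end{proof}

\begin{lemma}\label{le:fourier}
Let $\eta>0$ and let $\mu$ be a complex measure on $\RR$ which vanishes on $(-1,1)$, with $\int e^{\eta|A|}d|\mu|<\infty$. If $|\int e^{\ii\xi A\pm\eta A}d\mu(A)|\leq R$ for all real $\xi$, then $|\mu(\RR)|\leq R/\sinh\eta$.
\end{lemma}

\begin{proof}
The function
\[
m(A)=\frac{e^{-\eta}e^{-\eta|A-1|}-e^{-3\eta}e^{-\eta|A+1|}}{1-e^{-4\eta}}
\]
equals $e^{-\eta A}$ for $A\geq1$ and vanishes for $A\leq-1$. Since $e^{-\eta|A|}$ is the Fourier transform of a probability density, $m$ is the Fourier transform of a function with $L^1$ norm at most $(e^{-\eta}+e^{-3\eta})/(1-e^{-4\eta})=1/(2\sinh\eta)$. By Fubini's theorem $|\mu([1,\infty))|=|\int m(A)e^{\eta A}d\mu|\leq R/(2\sinh\eta)$. The other half line is treated in the same way.
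\end{proof}

\begin{lemma}\label{le:capacity}
The infimum of $\Ec(h)$ over admissible $h$ is at most $\min\left\{\frac{\beta}{4\pi gs},\frac{1}{2g\log(1+2s/\ell)}\right\}$.
\end{lemma}

\begin{proof}
For $\beta<\infty$ we have $\Ec(h)\leq\frac{\beta}{4\pi g}\int h'^2$, and we let $h'$ approximate $s^{-1}1_{[-s,0]}$ in $L^2$. For the second bound we take $h(t)=\chi(|t-\ell/2|)-1$, where $\chi$ is smooth and nonincreasing, equals $1$ on $[0,\ell/2]$ and vanishes on $[s+\ell/2,\infty)$. The quantity $\frac1{2\pi}\int|\nu||\widehat{h+1}|^2d\nu$ is the Dirichlet energy of the harmonic extension of $h+1$ to a half plane, so it does not exceed the energy of the radial extension. Since $|\tanh|\leq1$, we get $\Ec(h)\leq\frac1{2g}\int\chi'(r)^2r\,dr$. The infimum of the last integral is $1/\log(1+2s/\ell)$.
\end{proof}

\section{The steady current}\label{se:current}

We now fix $\kappa(t)=\lambda e^{\ii Vt}$ and switch the interaction on at time $0$. The mean number of quasiparticles transferred up to time $t$ is
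\[
N(t):=-\left\langle S(\kappa1_{[0,t]})\Omega,\,Q\,S(\kappa1_{[0,t]})\Omega\right\rangle,
\]
which is well defined because $\|QS_n\Omega\|\leq n\|S_n\Omega\|$. For $\re p\geq0$ we consider the series of \cite{FLeS96},
\begin{equation}\label{eq:Z}
Z_p(x):=\sum_{n\geq0}x^n\sum_{m_1\geq\dots\geq m_n\geq0}\ \prod_{j=1}^nw_p\big(m_j+g(n-j)\big),\qquad
w_p(v):=\frac{\Gamma(v+g)\Gamma(v+p+g)}{\Gamma(v+1)\Gamma(v+p+1)},
\end{equation}
where the $m_j$ are integers. Its convergence is part of Proposition \ref{pr:ode}.

\begin{thm}\label{thm:current}
Let $0<g<1/2$, $\lambda>0$, $V\in\RR$ and $\beta\in(0,\infty]$. There is a number $J$ such that
\begin{equation}\label{eq:rate}
|N(t+\ell)-N(t)-\ell J|\leq C\,\varepsilon(t,1),\qquad t>0,\quad0<\ell\leq1,
\end{equation}
where $C$ depends only on $g$ and $\lambda$. If $\beta<\infty$ and $k,x$ are given by \eqref{eq:kx}, then $Z_{-2\ii k}(x)\neq0$ and the current \eqref{eq:defI} is
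\begin{equation}\label{eq:FLeS}
I=\frac{V}{2\pi}-\frac{2g}{\beta}\im\frac{x\partial_xZ_{-2\ii k}(x)}{Z_{-2\ii k}(x)}=\frac{V}{2\pi}\,\Tc(k,x).
\end{equation}
\end{thm}

The first equality in \eqref{eq:FLeS} is the conjecture of \cite{FLeS96}; compare \cite[(1.20)]{BLZ99}. The proof occupies the rest of this section.

\subsection{Existence and analyticity in the bias}

We expand $S^*QS$ in nested commutators. The innermost one is $\ii[H_\kappa(u),Q]=-\ii\kappa_+(u)\psi_+(u)+\ii\kappa_-(u)\psi_-(u)$, and the others are evaluated as in Lemma \ref{le:retarded}. After a translation by $-u$ we obtain
\begin{equation}\label{eq:NF}
N(t)=-2\lambda\int_0^t\im F_u(V)\,du,
\end{equation}
where
\begin{equation}\label{eq:Fu}
F_u(V):=\sum_{m\geq1}\lambda^m\sum_\sigma c_1(\sigma)\int_{0>t_1>\dots>t_m>-u}e^{\ii V\sum_j\sigma_jt_j}\,\Wc_{(+,\sigma)}(0,t_1,\dots,t_m)\,dt .
\end{equation}
Only odd $m=2n-1$ contribute. In the nonvanishing terms $q_0,\dots,q_{m-1}\geq1$ and $q_m=0$, so \eqref{eq:abel} with $h(t)=t$ gives
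\begin{equation}\label{eq:area}
\sum_j\sigma_jt_j\geq|t_m| .
\end{equation}
We put $d_u=\int_{-u}^u|D|^{-2g}$. Using \eqref{eq:cauchy} and integrating first over the negative charges we get
\begin{equation}\label{eq:Fbound}
\sum_\sigma\int_{0>t_1>\dots>t_m>-u}|\Wc_{(+,\sigma)}|\,dt\leq\frac{n!\,d_u^{\,n}u^{n-1}}{n!\,(n-1)!}=\frac{d_u^{\,n}u^{n-1}}{(n-1)!}.
\end{equation}
Since $|c_1(\sigma)|\leq2^m$, it follows that $F_u$ is the Fourier transform of a finite measure on $[0,\infty)$, with total variation locally bounded in $u$. In particular $F_u(V)$ is defined for $\im V\geq0$.

\begin{prop}\label{pr:F}
There is a function $F$, bounded and continuous on $\im V\geq0$ and holomorphic on $\im V>0$, such that
\[
\Big|\int_t^{t+\ell}F_u(V)\,du-\ell F(V)\Big|\leq C\,\varepsilon(t,1),\qquad \im V\geq0,\quad t>0,\quad0<\ell\leq1,
\]
where $C$ depends only on $g$ and $\lambda$.
\end{prop}

\begin{proof}
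We denote the integral by $F_{t,\ell}(V)$. For real $V$, Lemma \ref{le:retarded}, \eqref{eq:factor} and translation invariance give
\[
F_{t,\ell}(V)=\sum_{j,l\geq0}\omega_{\kappa1_{[-t,0]}}(O_{jl}),\qquad
O_{jl}:=\int_0^\ell e^{\ii Vu}S_j(\kappa1_{[0,u]})^*\,\psi_+(u)\,S_l(\kappa1_{[0,u]})\,du .
\]
The rearrangement of the series is justified as in \eqref{eq:termbound}. The element $O_{jl}$ is a sum of $2^{j+l}$ monomials localized in $[0,1]$, with $j+l+1$ vertex operators and with kernels bounded by $\lambda^{j+l}/(j!\,l!)$. The sum of $\|\cdot\|_{[0,1]}$ over all these monomials is therefore bounded by a constant $C_0$ which depends only on $g$ and $\lambda$. Theorem \ref{thm:memory} b) yields
\[
|F_{t,\ell}(V)|\leq C_0,\qquad|F_{t,\ell}(V)-F_{t',\ell}(V)|\leq5C_0\,\varepsilon(t,1)\quad(t'\geq t).
\]
In the upper half plane $F_{t,\ell}$ is the Poisson integral of its boundary values, so both inequalities hold for $\im V\geq0$. Hence $F_{t,\ell}$ converges uniformly as $t\to\infty$. The limit is bounded, and it is additive in $\ell$ because $F_{t,\ell+\ell'}=F_{t,\ell}+F_{t+\ell,\ell'}$. It is thus linear in $\ell$.
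\end{proof}

Together with \eqref{eq:NF} this proves \eqref{eq:rate}, with
\begin{equation}\label{eq:J}
J=-2\lambda\im F(V).
\end{equation}

\subsection{Imaginary bias and the KMS condition}

In this subsection $\beta<\infty$ and $V=\ii\eta$, where $\eta=2\pi p/\beta$ and $p$ is a positive integer. Then $e^{\ii Vz}$ has period $\ii\beta$.

\begin{prop}\label{pr:matsubara}
For all sufficiently large integers $p$,
\begin{equation}\label{eq:matsubara}
\beta\lambda\,F(2\pi\ii p/\beta)\,Z_p(x)+x\partial_xZ_p(x)=0 .
\end{equation}
\end{prop}

\begin{proof}
Let $F_\infty$ be the series \eqref{eq:Fu} with $u=\infty$. We have $d_\infty<\infty$ and $e^{-\eta|t_m|}=\int_{|t_m|}^\infty\eta e^{-\eta u}du$. By \eqref{eq:area} and \eqref{eq:Fbound}, the term of order $2n-1$ in $F_\infty(\ii\eta)$ is an absolutely convergent integral bounded by $(2\lambda)^{2n-1}d_\infty^{\,n}\eta^{1-n}$. If $\eta>4\lambda^2d_\infty$, dominated convergence gives $F_u(\ii\eta)\to F_\infty(\ii\eta)$, and hence $F(\ii\eta)=F_\infty(\ii\eta)$. It is thus enough to prove \eqref{eq:matsubara} for $F_\infty$, in each order $r$ in $\lambda$.

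For $(z',z'')$ in the convex open set $\{0>\im z'>\im z''>-\beta\}$, we consider the polygonal path $0\to z'\to z''\to-\ii\beta$ and the integral
\[
R(z',z''):=\sum_\sigma(-\ii)^r\int_{z_1\prec\dots\prec z_r}e^{\ii V\sum_j\sigma_jz_j}\,\Wc_{(\sigma_r,\dots,\sigma_1,+)}(z_r,\dots,z_1,0)\,dz_1\cdots dz_r ,
\]
where $\prec$ is the order along the path. We parametrize the three segments affinely. For almost all values of the parameters the integrand is then holomorphic in $(z',z'')$. Since $|D(z)|\geq c\,\mathrm{dist}(z,\ii\beta\mathbb{Z})$, \eqref{eq:cauchy} shows that it is bounded in $L^{1+\delta}$ when $2g(1+\delta)<1$, uniformly as long as the lengths of the segments stay in a compact subset of $(0,\infty)$. By the theorems of Vitali and Morera, $R$ is holomorphic, and it extends continuously to the boundary points $(-s,-s-\ii\beta)$ with $s>0$.

If $z'$ and $z''$ are purely imaginary, the path is the segment from $0$ to $-\ii\beta$. Hence $R$ is constant on these points, and by the identity theorem it is constant everywhere. On this segment $D(-\ii\tau)=\frac\beta\pi\sin\frac{\pi\tau}\beta$, and the integrand is that of the Coulomb gas \eqref{eq:circle} with one positive charge fixed at $0$. By Proposition \ref{pr:jack} and rotation invariance, $R$ is the coefficient of $\lambda^r$ in
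\begin{equation}\label{eq:R1}
-\frac1{2\beta}\partial_\lambda Z_p=-\frac{1}{\beta\lambda}\,x\partial_xZ_p .
\end{equation}

We now evaluate $R$ at $(-s,-s-\ii\beta)$. By the KMS condition $D(z-\ii\beta)=D(-z)$, the points of the third segment can be replaced by their real parts, provided they are moved, in the same order, to the right end of the list of arguments. The exponential is unchanged because $p$ is an integer. The two horizontal segments then produce the series $S^*\psi_+(0)S$ on $[-s,0]$, with $\kappa_\pm(t)=\lambda e^{\pm\ii Vt}$. The proof of Lemma \ref{le:retarded} only uses the phase which $\Wc$ acquires when two adjacent real arguments are exchanged. Therefore
\[
R=\sum_{l+m=r}\sum_{\sigma',\sigma}(-1)^lc_1(\sigma)\int d\tau\int dt\;e^{\ii V(\sum_a\sigma'_az_a+\sum_j\sigma_jt_j)}\,\Wc_{(\sigma',+,\sigma)}(z_1,\dots,z_l,0,t_1,\dots,t_m),
\]
where $z_a=-s-\ii\tau_a$, $\beta>\tau_1>\dots>\tau_l>0$ and $0=t_0>t_1>\dots>t_m>-s$. In the nonvanishing terms $q_0,\dots,q_{m-1}\geq1$, $q_m\geq0$ and $\sum\sigma'_a=-q_m$. By \eqref{eq:abel} the exponential has modulus $e^{-\eta A}$, where
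\[
A=\sum_{j=1}^mq_{j-1}(t_{j-1}-t_j)+q_m(t_m+s).
\]
We have $A\geq s/2$ unless $q_m=0$ and $t_m>-s/2$. By \eqref{eq:cauchy} the integral of $|\Wc|$ grows at most polynomially in $s$, so only this exceptional region survives as $s\to\infty$. There the two groups of charges are separately neutral, and for $z=z_a-t_j$
\[
\log D(z)=\log\frac{\beta}{2\pi}-\frac{\ii\pi}2-\frac{\pi z}{\beta}+O(e^{-\pi s/\beta}).
\]
The affine part cancels by neutrality. Hence
\[
\Wc_{(\sigma',+,\sigma)}=\Wc_{\sigma'}(-\ii\tau)\,\Wc_{(+,\sigma)}(0,t)\,\big(1+O(e^{-\pi s/\beta})\big).
\]
Letting $s\to\infty$ we conclude that $R$ is the coefficient of $\lambda^r$ in $Z_pF_\infty(\ii\eta)$. Comparison with \eqref{eq:R1} proves the claim.
\end{proof}

\subsection{Return to real bias}

\begin{proof}[Proof of Theorem \ref{thm:current}]
It remains to prove \eqref{eq:FLeS}. By Propositions \ref{pr:F} and \ref{pr:ode}, the left hand side of \eqref{eq:matsubara} is bounded and continuous on $\re p\geq0$ and holomorphic in the interior. The zeros of such a function, unless it vanishes identically, satisfy the Blaschke condition $\sum\re p/(1+|p|^2)<\infty$. The large integers violate this condition. Hence \eqref{eq:matsubara} holds on the closed half plane, and in particular at $p=-2\ii k$, which corresponds to the real bias $V$. For $k\neq0$ the claim now follows from \eqref{eq:defI}, \eqref{eq:J} and Proposition \ref{pr:ode} b). For $k=0$ we have $Z_0(x)>0$ and all three members of \eqref{eq:FLeS} vanish.
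\end{proof}

\section{Low temperature}\label{se:low}

\subsection{The conductance}

The linear conductance is $G:=\lim_{V\to0}gI/V$. Without the impurity it equals $g/2\pi$.

\begin{thm}\label{thm:KF}
For $\beta<\infty$ we have $G=\frac{g}{2\pi}\Tc(0,x)$. For every $\lambda>0$, as $\beta\to\infty$,
\[
G\sim\frac{g^{2/g-2}}{2\pi}\,\frac{\Gamma(1/g)^4}{\Gamma(2/g)}\left(\frac{\Gamma(g)}{2\pi\lambda}\right)^{2/g}\left(\frac{2\pi}{\beta}\right)^{2/g-2}.
\]
\end{thm}

\begin{proof}
As in \cite{BLZ01}, we exchange the roles of the two exponentials in \eqref{eq:ode}. Taking $gy+\log(x/g^2)$ as the new variable $y$ we get
\[
-\phi''+(e^y+\tilde xe^{y/g})\phi=\tilde k^2\phi,\qquad
\Tc=\frac{\tilde x\int e^{y/g}\phi^2}{\int(ge^y+\tilde xe^{y/g})\phi^2},
\]
with $\tilde k=k/g$ and $\tilde x=g^{2/g-2}x^{-1/g}$. Let $|\tilde k|\leq1$, let $\tilde x\geq0$ be bounded, and normalize the decaying solution by $\phi(1)=1$. On $[1,\infty)$ the maximum principle bounds $\phi$ by the solution with $\tilde x=0$ and $\tilde k=1$, which decays faster than any exponential. The equation then gives a uniform bound on $\phi'(1)$. On $(-\infty,1]$, variation of constants and Gronwall's inequality give $|\phi(y)|\leq C(1+|y|)$ uniformly. By compactness and uniqueness of the decaying solution, $\phi$ depends continuously on $(\tilde k,\tilde x)$, and by dominated convergence so do the integrals above. This proves the first claim.

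For $\tilde k=\tilde x=0$ the solution is proportional to $K_0(2e^{y/2})$, and $\int_\RR e^{cy}K_0(2e^{y/2})^2dy=\Gamma(c)^4/(4\Gamma(2c))$ for $c>0$ by \cite[6.576.4]{GR07}. Hence $\Tc(0,x)\sim\tilde x\,\Gamma(1/g)^4/(g\Gamma(2/g))$ as $x\to\infty$, and we insert \eqref{eq:kx}.
\end{proof}

\subsection{The current in the vacuum}

\begin{thm}\label{thm:vacuum}
Let $\beta=\infty$ and $V\neq0$, and put $a=(2\pi\lambda/\Gamma(g))^2(2/|V|)^{2-2g}$. Then
\begin{equation}\label{eq:T0}
I=\frac{V}{2\pi}\,\Tc_0(a),\qquad\Tc_0(a):=\frac12\int_0^{v_0}\frac{dv}{\sqrt{1-v-av^g}},
\end{equation}
where $v_0$ is the positive zero of the radicand.
\end{thm}

\begin{proof}
For fixed $t$, $N(t)$ converges to its vacuum value as $\beta\to\infty$. This follows from \eqref{eq:Fu} by dominated convergence, using \eqref{eq:cauchy} and $|D(t)|\geq|t|$. The right hand side of \eqref{eq:rate} is at most $C(1+2t)^{-g}$ for all $\beta$. Hence $J$ converges to its vacuum value too, and we have to show that $\Tc(k,a|k|^{2-2g})\to\Tc_0(a)$ as $|k|\to\infty$.

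After a translation by $2\log|k|$, \eqref{eq:ode} reads $k^{-2}\phi''=(U-1)\phi$ with $U=e^y+ae^{gy}$. The function $E=k^{-2}\phi'^2+(1-U)\phi^2$ satisfies $E'=-U'\phi^2$ and vanishes at $+\infty$. We normalize $\phi$ by $E(-\infty)=1$. Then $-dE$ is a probability measure and $\Tc=\int(e^y/U')(-dE)$. Moreover
\[
\frac{1}{2k^2}(\phi^2)''=E+2(1-U)\frac{E'}{U'} .
\]
The left hand side tends to zero as a distribution, because $\phi^2=-E'/U'$ is bounded in $L^1_{\rm loc}$. Let $E_0$ be a subsequential limit of the monotone functions $E$. It solves $U'E_0+2(1-U)E_0'=0$, so it is a multiple of $|1-U|^{1/2}$ on each of the intervals $\{U<1\}$ and $\{U>1\}$. On the second one it vanishes, being bounded. Where $U\leq1/2$ we have $\phi^2\leq2$ and therefore $1-E\leq2U$, which forces $E_0=\sqrt{1-U}$ on the first interval. Thus $-dE$ converges weakly to the probability measure $\frac12U'(1-U)^{-1/2}1_{\{U<1\}}dy$. Since $e^y/U'$ is bounded and continuous, the substitution $v=e^y$ gives \eqref{eq:T0}.
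\end{proof}

\begin{rem}
Two Beta integrals give, for $0<\re z<1/g$,
\[
\int_0^\infty a^{z-1}\Tc_0(a)\,da=\frac{\Gamma(3/2)\Gamma(z)\Gamma(1-gz)}{\Gamma(3/2+(1-g)z)} .
\]
The residues at $z=-n$ and at $z=n/g$ produce the terms of the weak and of the strong backscattering series of \cite{FLS95}. Their representation by a single integral goes back to \cite{FS98}. Rescaling $v$ in \eqref{eq:T0} shows that $a^{1/g}\Tc_0(a)$ has a positive limit as $a\to\infty$. Hence $I$ is asymptotically proportional to $V^{2/g-1}$ as $V\downarrow0$, as predicted in \cite{KF92}.
\end{rem}

\appendix

\section{The Coulomb gas on the circle}

The following computation is due to Fendley, Lesage and Saleur \cite{FLeS95,FLeS96}.

\begin{prop}\label{pr:jack}
Let $p\geq0$ be an integer and let $x$ be as in \eqref{eq:kx}. With $\sigma_j=1$ for $j\leq n$ and $\sigma_j=-1$ for $j>n$,
\begin{equation}\label{eq:circle}
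Z_p(x)=\sum_{n\geq0}\frac{\lambda^{2n}}{(n!)^2}\int_{[0,\beta]^{2n}}e^{2\pi\ii p\sum_j\sigma_j\tau_j/\beta}\prod_{j<l}\left|\frac\beta\pi\sin\frac{\pi(\tau_j-\tau_l)}{\beta}\right|^{2g\sigma_j\sigma_l}d\tau .
\end{equation}
\end{prop}

\begin{proof}
Let $P_m$, $m_1\geq\dots\geq m_n\geq0$, be the Jack polynomials in $n$ variables with parameter $1/g$. Let $d\varpi$ be $\frac1{n!}\prod_{j<l}|z_j-z_l|^{2g}$ times the normalized Haar measure of the torus $\{|z_j|=1\}$. We use the following facts from \cite[Chapter VI, (4.17) and \S10]{Mac95}. The $P_m$ are homogeneous of degree $|m|=\sum m_j$, have real coefficients and are orthogonal in $L^2(\varpi)$. They satisfy $P_{m+p}=(z_1\cdots z_n)^pP_m$, where $p$ is added to every $m_j$. Finally
\[
\prod_{j,l}(1-z_jz'_l)^{-g}=\sum_mb_mP_m(z)P_m(z'),\qquad
b_m\|P_m\|^2=\prod_{j=1}^n\frac{\Gamma(m_j+g(n-j)+g)}{\Gamma(g)\,\Gamma(m_j+g(n-j)+1)} .
\]
It follows that for $0<r<1$
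\[
\iint\prod_j(z_j\overline{z'_j})^p\prod_{j,l}|1-rz_j\overline{z'_l}|^{-2g}\,d\varpi(z)\,d\varpi(z')=\sum_mr^{2|m|+np}\,b_m\|P_m\|^2\,b_{m+p}\|P_{m+p}\|^2 .
\]
We let $r\uparrow1$. On the right the convergence is monotone. On the left it is dominated, by Lemma \ref{le:cauchy} and because $|1-r\zeta|^2\geq r|1-\zeta|^2$ for $|\zeta|=1$. The $n$-th term of \eqref{eq:circle} is $(\lambda\beta)^{2n}(2\pi/\beta)^{2gn}=x^n\Gamma(g)^{2n}$ times the limit, in agreement with \eqref{eq:Z}.
\end{proof}

\section{The Schr\"odinger equation}

The relation between the current and \eqref{eq:ode} was found in \cite{BLZ01} by means of functional relations for $Q$-operators. We derive what we need directly from \eqref{eq:Z}.

\begin{prop}\label{pr:ode}
Let $x>0$.
\begin{itemize}
\item[a)] $Z_p(x)$ and $x\partial_xZ_p(x)$ are bounded and holomorphic in $p$ on $\re p\geq0$.
\item[b)] If $p=-2\ii k$ with $k\in\RR\setminus\{0\}$, then $Z_p(x)\neq0$ and
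$\displaystyle\im\frac{x\partial_xZ_p(x)}{Z_p(x)}=\frac kg\big(1-\Tc(k,x)\big)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $Z_p(x;v)$ be the series \eqref{eq:Z} with $v$ added to every argument of $w_p$. Euler's Beta integral gives $|\Gamma(z+g)/\Gamma(z+1)|\leq C(1+\re z)^{g-1}$ for $\re z\geq-3g/4$. We drop the ordering of the $m_j$ and use $2g<1$. For $\re v\geq-3g/4$ and $\re(v+p)\geq-3g/4$, the coefficient of $x^n$ is then bounded by
\[
\prod_{j=1}^{n}\sum_{m\geq0}C(m+j)^{2g-2}\leq C'^{\,n}(n!)^{2g-1}.
\]
Hence $Z_p(x;v)$ is entire in $x$. Together with its derivative in $x$, it is bounded and holomorphic in $(p,v)$ in this region, which proves a). Furthermore $Z_p(x;v)\to1$ as $v\to+\infty$.

Separating the terms with $m_n=0$ from the others we find
\[
Z_p(x;v)=Z_p(x;v+1)+x\,w_p(v)\,Z_p(x;v+g).
\]
For $\Phi(v):=\Gamma(v)\Gamma(v+p)Z_p(x;v)$ this reads $v(v+p)\Phi(v)=\Phi(v+1)+x\Phi(v+g)$. Now let $p=-2\ii k$. The function $\Phi$ decays exponentially on vertical lines, so
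\[
\phi(y):=\frac1{2\pi\ii}\int_{\re v=c}\Phi(v)\,e^{-(v+p/2)y}\,dv
\]
does not depend on $c>0$ and solves \eqref{eq:ode}. It is not identically zero because $\Phi$ is not, and it is real because $\Phi(v-p/2)$ is real for real $v$. Taking $c$ large shows that $\phi$ and its derivatives decay faster than any exponential at $+\infty$. If we move the contour to $\re v=-g/2$, we cross simple poles at $v=0$ and $v=-p$. Since $Z_p(x;-p)=Z_{-p}(x)=\overline{Z_p(x)}$, we obtain as $y\to-\infty$
\[
\phi(y)=\alpha e^{\ii ky}+\overline\alpha e^{-\ii ky}+O(e^{gy/2}),\qquad\alpha=\Gamma(p)Z_p(x),
\]
and this expansion may be differentiated with respect to $y$ and $x$.

We put $U=e^y+xe^{gy}$ and denote $x\partial_x$ by a dot. By \eqref{eq:ode},
\[
\big(\phi'^2+(k^2-U)\phi^2\big)'=-U'\phi^2,\qquad(\dot\phi'\phi-\dot\phi\phi')'=xe^{gy}\phi^2 .
\]
Integrating over $\RR$ we get
\[
\int U'\phi^2=4k^2|\alpha|^2,\qquad x\int e^{gy}\phi^2=4k\im(\dot\alpha\overline\alpha).
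\]
The first identity shows that $\alpha\neq0$. Dividing the second one by the first gives b), because $gx\int e^{gy}\phi^2=(1-\Tc)\int U'\phi^2$.
\end{proof}

\begin{thebibliography}{FLeS96}

\bibitem[Ara73]{Ara73}
H.~Araki, \emph{Relative Hamiltonian for faithful normal states of a von Neumann algebra}, Publ. Res. Inst. Math. Sci. \textbf{9} (1973), 165--209.

\bibitem[BFR21]{BFR21}
D.~Bahns, K.~Fredenhagen, and K.~Rejzner, \emph{Local nets of von Neumann algebras in the Sine-Gordon model}, Commun. Math. Phys. \textbf{383} (2021), 1--33.

\bibitem[BLZ99]{BLZ99}
V.~V. Bazhanov, S.~L. Lukyanov, and A.~B. Zamolodchikov, \emph{On nonequilibrium states in QFT model with boundary interaction}, Nucl. Phys. B \textbf{549} (1999), 529--545, [arXiv:hep-th/9812091].

\bibitem[BLZ01]{BLZ01}
V.~V. Bazhanov, S.~L. Lukyanov, and A.~B. Zamolodchikov, \emph{Spectral determinants for Schr\"odinger equation and Q-operators of conformal field theory}, J. Stat. Phys. \textbf{102} (2001), 567--576, [arXiv:hep-th/9812247].

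\bibitem[BPR23]{BPR23}
D.~Bahns, N.~Pinamonti, and K.~Rejzner, \emph{Equilibrium states for the massive Sine-Gordon theory in the Lorentzian signature}, J. Math. Anal. Appl. \textbf{526} (2023), 127249.

\bibitem[BR18]{BR18}
D.~Bahns and K.~Rejzner, \emph{The quantum Sine Gordon model in perturbative AQFT}, Commun. Math. Phys. \textbf{357} (2018), 421--446.

\bibitem[DT99]{DT99}
P.~Dorey and R.~Tateo, \emph{Anharmonic oscillators, the thermodynamic Bethe ansatz and nonlinear integral equations}, J. Phys. A \textbf{32} (1999), L419--L425.

\bibitem[FL14]{FL14}
K.~Fredenhagen and F.~Lindner, \emph{Construction of KMS states in perturbative QFT and renormalized Hamiltonian dynamics}, Commun. Math. Phys. \textbf{332} (2014), 895--932.

\bibitem[FLeS95]{FLeS95}
P.~Fendley, F.~Lesage, and H.~Saleur, \emph{Solving 1d plasmas and 2d boundary problems using Jack polynomials and functional relations}, J. Stat. Phys. \textbf{79} (1995), 799--819.

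\bibitem[FLeS96]{FLeS96}
P.~Fendley, F.~Lesage, and H.~Saleur, \emph{A unified framework for the Kondo problem and for an impurity in a Luttinger liquid}, J. Stat. Phys. \textbf{85} (1996), 211--249.

\bibitem[FLS95]{FLS95}
P.~Fendley, A.~W.~W. Ludwig, and H.~Saleur, \emph{Exact nonequilibrium transport through point contacts in quantum wires and fractional quantum Hall devices}, Phys. Rev. B \textbf{52} (1995), 8934--8950.

\bibitem[FMU03]{FMU03}
J.~Fr\"ohlich, M.~Merkli, and D.~Ueltschi, \emph{Dissipative transport: thermal contacts and tunnelling junctions}, Ann. Henri Poincar\'e \textbf{4} (2003), 897--945.

\bibitem[Fr\"o76]{Fro76}
J.~Fr\"ohlich, \emph{Classical and quantum statistical mechanics in one and two dimensions: two-component Yukawa and Coulomb systems}, Commun. Math. Phys. \textbf{47} (1976), 233--268.

\bibitem[FS98]{FS98}
P.~Fendley and H.~Saleur, \emph{Self-duality in quantum impurity problems}, Phys. Rev. Lett. \textbf{81} (1998), 2518--2521.

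\bibitem[FZ85]{FZ85}
M.~P.~A. Fisher and W.~Zwerger, \emph{Quantum Brownian motion in a periodic potential}, Phys. Rev. B \textbf{32} (1985), 6190--6206.

\bibitem[GR07]{GR07}
I.~S. Gradshteyn and I.~M. Ryzhik, \emph{Table of integrals, series, and products}, 7th ed., Academic Press, 2007.

\bibitem[HH07]{HH07}
J.~E. Han and R.~J. Heary, \emph{Imaginary-time formulation of steady-state nonequilibrium: application to strongly correlated transport}, Phys. Rev. Lett. \textbf{99} (2007), 236808.

\bibitem[HW10]{HW10}
J.~Honer and U.~Weiss, \emph{Nonlinear conductance and noise in boundary sine-Gordon and related models}, 2010, [arXiv:1003.0366].

\bibitem[JP02]{JP02}
V.~Jak\v{s}i\'c and C.-A. Pillet, \emph{Non-equilibrium steady states of finite quantum systems coupled to thermal reservoirs}, Commun. Math. Phys. \textbf{226} (2002), 131--162.

\bibitem[KF92]{KF92}
C.~L. Kane and M.~P.~A. Fisher, \emph{Transmission through barriers and resonant tunneling in an interacting one-dimensional electron gas}, Phys. Rev. B \textbf{46} (1992), 15233--15262.

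\bibitem[LS99]{LS99}
F.~Lesage and H.~Saleur, \emph{Perturbation of infra-red fixed points and duality in quantum impurity problems}, Nucl. Phys. B \textbf{546} (1999), 585--620, [arXiv:cond-mat/9812045].

\bibitem[Mac95]{Mac95}
I.~G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[MS77]{MS77}
O.~A. McBryan and T.~Spencer, \emph{On the decay of correlations in $SO(n)$-symmetric ferromagnets}, Commun. Math. Phys. \textbf{53} (1977), 299--302.

\end{thebibliography}
\end{document}
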